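# Mean-field limit of liquids in large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maimbourg, Kurchan and Zamponi predicted in 2016 that the equilibrium dynamics of a simple liquid reduces, as the dimension $d$ tends to infinity, to a self-consistent scalar equation with memory. We prove this for smooth finite-range potentials, for Newton and Langevin dynamics, on every bounded time interval. In Euclidean space the result holds at packing fraction $\varphi\,d\,2^{-d}$ with $\varphi$ below an explicit constant. In the Mari–Kurchan model it holds for every $\varphi$. We also prove that the limiting dynamics is arrested for large $\varphi$. The proof treats the liquid as a non-exchangeable system on its sparse contact graph, and closes the equations by adding one branch to a tree.

**Contents.** 1. Introduction. 2. Notations, basic definitions and sketch of the proof. 3. The equilibrium state is locally a tree. 4. A hierarchy indexed by depth. 5. Adding a branch. 6. Proof of the main results. A. Uniqueness for the limiting system.

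## 1. Introduction. Liquids in large dimension

We study classical particles on the torus $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$, with $L\ge d$ arbitrary, evolving by
$$
dx_i=\frac1d\,p_i\,dt,\qquad dp_i=-\frac1d\sum_{j\ne i}\nabla v(x_{ij})\,dt-\zeta p_i\,dt+\sqrt{2\zeta}\,dW_i. \tag{1.1}
$$
The $W_i$ are independent Wiener processes and $\zeta\ge0$. The case $\zeta=0$ is Newton's dynamics. The temperature is $1$, and the factors $1/d$ only fix the unit of time. The potential varies on the scale $1/d$ near distance $1$:
$$
v(x)=\bar v(h(x)),\qquad h(x)=\tfrac d2(|x|^2-1).
$$
We call $h$ the *gap*. With $F=-\bar v'$, we assume that
$$
\bar v\in C^3(\mathbb R),\qquad \bar v\ge0,\qquad \bar v=0\text{ on }[0,\infty),\qquad F,F',F''\text{ are bounded}. \tag{1.2}
$$

Let $\omega_d$ be the volume of the unit ball. Fix $\varphi>0$ and set
$$
\rho=\frac{\varphi d}{\omega_d},\qquad f=1-e^{-v},\qquad b=\varphi\int_{\mathbb R}e^a\big(1-e^{-\bar v(a)}\big)\,da .
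$$
At density $\rho$, balls of diameter $1$ have packing fraction $\varphi d2^{-d}$, and each particle interacts with order $d$ others.

We consider two stationary systems, each with a tagged particle $0$. In both, the initial momenta are independent standard Gaussian vectors.

* **(E) The Euclidean liquid.** Here $x_{ij}=x_i-x_j$. The positions follow the Palm law of the grand canonical Gibbs measure with potential $v$ and activity $z=\rho\exp(\rho\int f)$.
* **(MK) The Mari–Kurchan model** [16]. There are $N=\lceil\rho L^d\rceil$ particles, and $x_{ij}=x_i-x_j-\sigma_{ij}$, where the shifts $\sigma_{ij}=-\sigma_{ji}\in\mathbb T_L$ are constant in time. Positions and shifts have joint density proportional to $\exp(-\sum_{i<j}v(x_{ij}))$. This is the planted equilibrium used in [4].

### 1.1. The predicted dynamics

Set $\mu(da)=\varphi\,e^{a-\bar v(a)}da$. The unknown of the limiting problem is a continuous, even, positive definite function $c$ with $c(0)=1$. Let $\gamma$ be the centered Gaussian process with covariance $c(t-s)$, and let $H^a$ solve
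$$
\dot H^a_t=\sqrt2\,\gamma_t+2\int_0^tc(t-s)\big(1+F(H^a_s)\big)\,ds,\qquad H_0^a=a. \tag{1.3}
$$
The self-consistency condition is that, for $t\ge0$,
$$
\dot c(t)+\zeta c(t)+\int_0^tM(t-s)c(s)\,ds=0,\qquad M(t)=\int F(a)\,\mathbb E F(H^a_t)\,\mu(da). \tag{1.4}
$$
The mean square displacement is $\Delta(t)=2\int_0^t(t-s)c(s)\,ds$.

Applying the operator in (1.4) to (1.3) gives the form used in physics,
$$
\ddot H+\zeta\dot H+\int_0^tM(t-s)\dot H_s\,ds=2\big(1-\bar v'(H)\big)+\sqrt2\,\Xi,
$$
where $\Xi$ is Gaussian with covariance $2\zeta\delta(t-s)+M(|t-s|)$.

Up to normalization, these are the equations that Maimbourg, Kurchan and Zamponi [14] obtained by path integrals. They are the microscopic basis of the mean-field theory of structural glasses [19]. Formal cavity derivations appear in [1, 13, 20], and the numerical solution in [15] shows a transition to an arrested phase. To our knowledge, no proof was available for any $\varphi>0$ in either model.

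Equations with memory have been derived rigorously for spin glasses [2] and for gradient flows with random data [3]. There, a single dense matrix with independent entries supplies the randomness. The Euclidean liquid has no external disorder, and its interaction graph is sparse, geometric and time-dependent.

### 1.2. The use of trees for systems on sparse graphs

Jabin, Poyato and Soler [7] derived the mean-field limit for agents whose weights $w_{ij}$ are individually small and have bounded row and column sums. Their key observation is that such systems are governed by observables indexed by trees. The evolution on a tree is expressed through the trees obtained by attaching one more leaf. Stability follows by iterating this hierarchy many times and closing it with a crude bound.

The contact graph of a liquid, with weights $1/d$, has this scaling at typical particles. The theorem of [7] does not apply, because the $O(d)$ forces on a particle have size one and nearly orthogonal directions. Each neighbour therefore reacts back at order one, and this produces memory.

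Our proof nevertheless has parallels with [7]. The matrices $Q_i$ of (2.2) resemble row sums, a hierarchy reduces the dynamics to a tree, and the effect of attaching one branch closes the equations. This last step is a rigorous version of the cavity picture of [1, 13, 20]. The approximation of sparse networks by trees is related to [10], and the use of stationarity for a priori bounds goes back to Lanford [11].

### 1.3. Our new results

**Theorem 1.1.** *Assume (1.2). For all $\varphi>0$ and $\zeta\ge0$, system (1.3)–(1.4) has a unique solution. Consider (MK) with any $\varphi>0$, or (E) with $b<\frac12\log\frac54$. Then, for all $T>0$ and $a_*\in\mathbb R$, the following hold as $d\to\infty$.*

*(i) With $u_0(t)=\int_0^tp_0$, for all $s,t\in[0,T]$,*
$$
\frac1d\,p_0(t)\cdot p_0(s)\to c(t-s),\qquad \frac1d\,|u_0(t)|^2\to\Delta(t)\qquad\text{in }L^2 .
$$

*(ii) Choose $j$ uniformly among the particles with $h(x_{0j}(0))\le a_*$. Then $h(x_{0j}(\cdot))$ converges in law in $C([0,T])$ to $H^a$, where $a$ is independent of $\gamma$ and has the normalized law $\mu|_{(-\infty,a_*]}$.*

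**Theorem 1.2 (Dynamical arrest).** *Assume (1.2) and $\bar v\not\equiv0$. There is $\varphi_0$, depending only on $\bar v$, such that for all $\varphi\ge\varphi_0$ and $\zeta\ge0$,*
$$
\sup_{t\ge0}\Delta(t)\le \frac 8{M(0)}.
$$

The restriction on $b$ in (E) is used only for the static Proposition 3.1. Extending that proposition to every $\varphi$ would determine the exponential rate of the optimal sphere packing density (Remark 3.3). We therefore derive the arrested regime from particles only for (MK).

We do not treat hard-sphere, overdamped or out-of-equilibrium dynamics. We also do not locate the transition or prove diffusion below it.

## 2. Notations, basic definitions and sketch of the proof

### 2.1. Notations

Throughout, $d$ is large. Constants $C,\kappa>0$ may depend on $\bar v,\varphi,\zeta,T$ and on moment exponents, but not on $d$ or $L$. We set
$$
k=\lceil d^{0.3}\rceil,\qquad R=1+d^{-0.4},\qquad R'=1+2d^{-0.4}.
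$$
Let $u_i(t)=\int_0^tp_i$, so that $x_{ij}(t)=x_{ij}(0)+(u_i-u_j)/d$. The force on $i$ is $\mathcal F_i=\sum_jG(x_{ij})$, where $G(y)=F(h(y))\,y$. We often use the identity
$$
h(y+\delta/d)=h(y)+y\cdot\delta+\frac{|\delta|^2}{2d}. \tag{2.1}
$$

A pair with $|x_{ij}|\le1$ is a *contact*. Define
$$
q_y(w)^2=\mathbf 1_{|y|\le1}\Big((y\cdot w)^2+\frac{|w|^2}d\Big),\qquad w\cdot Q_iw=\sum_jq_{x_{ij}}(w)^2 . \tag{2.2}
$$
Particle $i$ has at most $d\|Q_i\|$ contacts. We write $Q_i^+$ for the same matrix with the indicator of $|y|\le1+1/d$.

We use three standard tools.

* **The Georgii–Nguyen–Zessin (GNZ) formula** [17]. For the Gibbs process $X$,
$$
\mathbb E\sum_{w\in X}U(w,X\setminus w)=\mathbb E\int U(w,X)\lambda(w|X)\,dw,\qquad \lambda(w|X)=z\prod_{y\in X}e^{-v(w-y)}.
$$
For a Poisson process, $\lambda$ is the intensity and this is Mecke's formula.
* **The Poisson Poincaré inequality** [12]. For a Poisson process $X$ with intensity measure $\nu$,
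$$
\operatorname{Var}U\le\int\mathbb E\big(U(X+w)-U(X)\big)^2\nu(dw).
$$
* **Gaussian inequalities** [18]. On Wiener space, $\operatorname{Var}U\le\mathbb E|DU|^2$. For a standard Gaussian vector $p$ and a vector field $Y(p)$,
$$
\mathbb E\,(p\cdot Y-\operatorname{div}Y)^2\le\mathbb E|Y|^2+\mathbb E\|DY\|_{\rm HS}^2. \tag{2.3}
$$

### 2.2. Neighbourhoods and tree systems

Join two particles when $|x_{ij}|\le R$, and call *depth* the graph distance to $0$. The *$(R,\ell)$-neighbourhood* consists of the vertices of depth at most $\ell$, the edges with an endpoint of depth less than $\ell$, and the vectors $x_{ij}$ of those edges, all up to relabelling. Vertices of depth less than $\ell$ are called *inner*. The same definition applies with $R'$ in place of $R$.

**Definition 2.1 (Tree system of depth $\ell$).** Start from a root $0$. Each vertex of generation less than $\ell$ has children whose edge vectors $x_{ij}$ form an independent Poisson process on $\mathbb T_4$ with intensity $\rho e^{-v}$. The momenta are independent standard Gaussian vectors. The system evolves by (1.1), with forces acting only along tree edges. Its neighbourhoods also use tree edges only.

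Given the combinatorial tree, the edge vectors are independent with density proportional to $e^{-v}$. This is the Gibbs measure of the tree. The system is therefore stationary, and it is invariant under time reversal combined with $p\mapsto-p$.

We always take $\ell\le k+1$. Counting offspring, the $(R',\ell)$-neighbourhood $\mathcal N'$ satisfies
$$
\mathbb E|\mathcal N'|\le e^{3d^{0.9}},\qquad\text{while}\qquad \mathbb E\,\#\{\text{all vertices}\}\le e^{Ckd\log d}. \tag{2.4}
$$

### 2.3. Sketch of the proof

⋄ *Step 1: Statics.* Section 3 shows that the $(R',k)$-neighbourhood of the tagged particle is exponentially close in total variation to that of a tree system.

⋄ *Step 2: Reduction to a tree.* Stationarity bounds the matrices $Q_i$ at all times. In Section 4, a hierarchy in the depth then shows that the root does not feel what lies beyond depth $k$.

⋄ *Step 3: Adding a branch.* A new branch pushes the root in a direction independent of the rest of the tree. Section 5 shows that the response is linear and is given by the velocity correlation.

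⋄ *Step 4: Identifying the limit.* Applying Step 3 at both ends of an edge gives (1.3), and time reversal gives (1.4). This is done in Section 6.

## 3. The equilibrium state is locally a tree

**Proposition 3.1.** *Under the assumptions of Theorem 1.1, the $(R',k)$-neighbourhood of the tagged particle is within $Ce^{-\kappa d}$ in total variation of that of the tree system. Its mean size is at most $e^{Cdk}$. In case (E), the density $\rho_*$ and the pressure $P=L^{-d}\log Z$ satisfy*
$$
\rho_*=\rho\,\big(1+O(e^{-\kappa d})\big),\qquad P=\Big(\rho+\frac{\rho^2}2\int f\Big)\big(1+O(e^{-\kappa d})\big). \tag{3.1}
$$

Formula (3.1) is the equation of state predicted by Frisch and Percus [5]. The lower bound through Jensen's inequality follows Jenssen, Joos and Perkins [8]. The upper bound uses the near positivity of $\hat f$, an idea used for spectral gaps in [9] and, at these densities, in [6]. We make no claim of priority for (3.1). What we need is the statement on neighbourhoods.

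Consider (E), and put $r=2/\sqrt5$. We can choose $\epsilon=e^{-\kappa d}$ so that
$$
z\,\omega_dr^d\le\epsilon,\qquad z\,|B(0,R')\cap B(w,1)|\le\epsilon\ \text{ for }|w|\ge r,\qquad z\,\hat g\ge-\epsilon, \tag{3.2}
$$
where the last bound holds for every radial $g$ with $0\le g\le\mathbf 1_{B(0,1)}$.

Indeed, $z\omega_d=e^{(b+o(1))d}$, and the intersection in (3.2) lies in a ball of radius $(R'^2-r^2/4)^{1/2}=r+o(1)$. For the last bound, the uniform measure on the unit sphere has Fourier transform $\nu!\,(2/t)^\nu J_\nu(t)$, with $\nu=d/2-1$. Since $J_\nu>0$ on $(0,\nu]$ and $|J_\nu|\le1$ [21], this transform is at least $-C\sqrt d\,(2/e)^{d/2}$. Finally, $e/2>5/4$.

Let $Y$ be a finite set with $|Y|\epsilon\le10^{-2}$, and let $0\le\psi\le1$ be supported in $\bigcup_{y\in Y}B(y,R')$. Define
$$
I=\bigcup_{y\in Y}B(y,r),\qquad E=\mathbf 1_{X\cap I=\emptyset},\qquad \Phi=\int_{I^c}\psi(w)\lambda(w|X\setminus I)\,dw,
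$$
$$
\Pi_s=\prod_{w\in X}(1-s\psi(w)),\qquad \alpha=1+3|Y|\epsilon .
$$
By (3.2), adding any one point to $X$ decreases $\Phi$ by an amount in $[0,|Y|\epsilon]$.

**Lemma 3.2.** *Let $\Psi\ge0$ be bounded, with $\Psi(X+w)\le e^{\alpha|Y|\epsilon}\Psi(X)$ for all $w$. Then*
$$
\mathbb E[\Psi E\,\Pi_1]\ge\mathbb E[\Psi E\,e^{-\alpha\Phi}],\qquad \mathbb E[E\,\Pi_1]\le\mathbb E[E\,e^{-\Phi}].
$$

*Proof.* Let $U_s=\Psi Ee^{-\alpha(1-s)\Phi}$. The GNZ formula gives
$$
\frac d{ds}\mathbb E[U_s\Pi_s]=\mathbb E\Big[\Pi_s\Big(\alpha\Phi U_s-\int_{I^c}\psi(w)\lambda(w|X)\,U_s(X+w)\,dw\Big)\Big].
$$
We have $U_s(X+w)\le e^{2\alpha|Y|\epsilon}U_s(X)\le\alpha U_s(X)$. When $E=1$, we also have $\int_{I^c}\psi\lambda(\cdot|X)=\Phi$. The derivative is therefore nonnegative, which proves the first inequality.

For the second, replace $\Psi$ and $\alpha$ by $1$. Then $U_s(X+w)\ge U_s(X)$ for $w\notin I$, so the derivative is nonpositive. ∎

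*Proof of Proposition 3.1.* Steps 1 to 3 concern (E).

⋄ *Step 1: Upper bound on the density.* Let $E_x,\Phi_x$ correspond to $Y=\{x\}$ and $\psi=f(x-\cdot)$. Set
$$
m(x)=zE_xe^{-\alpha\Phi_x},\qquad \bar m=\mathbb E\,m(0),\qquad g=f\,\mathbf 1_{|x|\ge r}.
$$
Lemma 3.2 with $\Psi=m(0)$ gives $\mathbb E[m(0)\lambda(y|X)]\ge\mathbb E[m(0)m(y)]$. Moreover $\Phi_0\ge\int g(y)\lambda(y|X)\,dy$. By concavity of $t\log(z/t)$,
$$
\bar m\log\frac z{\bar m}\ge\mathbb E[m(0)\Phi_0]\ge\int g(y)\,\mathbb E[m(0)m(y)]\,dy\ge\bar m^2\int g-\epsilon\bar m .
$$
The last inequality uses (3.2). The Fourier coefficients of $y\mapsto\mathbb E[m(0)m(y)]$ are nonnegative, the zeroth is at least $\bar m^2$, and their sum is $\mathbb E\,m(0)^2\le z\bar m$.

Since $\log(z/\rho)=\rho\int f\le\rho\int g+\epsilon$, it follows that $\bar m\le\rho e^{2\epsilon}$.

The GNZ formula and (3.2) give $\mathbb E[\lambda(0|X)(1-E_0)]\le\epsilon\rho_*$. The second part of Lemma 3.2 and Hölder's inequality then yield
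$$
(1-\epsilon)\rho_*\le z\,\mathbb E[E_0e^{-\Phi_0}]\le z(\bar m/z)^{1/\alpha}\le\rho e^{2\epsilon}(z/\rho)^{3\epsilon}.
$$
Hence $\rho_*\le\rho(1+Cd\epsilon)$.

⋄ *Step 2: Void probabilities.* Let $|Y|\le\epsilon^{-1/4}$. Then $\pi:=\mathbb E E\ge1-2|Y|\epsilon$ and $\mathbb E[E\Phi]\le\rho_*\int\psi$. Also $\rho\int\psi\le|Y|e^{o(d)}$. Lemma 3.2 and Jensen's inequality give
$$
\mathbb E\,\Pi_1\ge\pi\exp\Big(-\frac{\alpha\rho_*}\pi\int\psi\Big)\ge(1-\epsilon^{1/3})\exp\Big(-\rho\int\psi\Big). \tag{3.3}
$$
Taking $\psi=f$ gives $\rho_*\ge(1-\epsilon^{1/3})\rho$.

All these bounds remain valid when $\rho$ is decreased and $z=\rho e^{\rho\int f}$ is decreased with it. Integrating $z\,\partial_zP=\rho_*$ proves (3.1).

⋄ *Step 3: Neighbourhoods.* Embed the $(R',k)$-neighbourhood of the tree system in $\mathbb T_L$ by summing edge vectors from the root. This gives a set $Y\ni0$, with no winding since $L\ge d$. Call $Y$ *regular* if $|Y|\le\epsilon^{-1/4}$ and only tree neighbours lie within distance $R'$ of each other.

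We claim that $Y$ is regular with probability $1-Ce^{-\kappa d}$. Given the combinatorial tree, the edge vectors are independent and isotropic. Fix a path in the tree. Except with probability $Cke^{-\kappa d}$, each step has length at least $0.9$ and has cosine at least $-0.1$ with the sum of the previous steps. By induction, every partial sum of two or more steps then has squared length at least $0.9\cdot1.62>R'^2$. A union bound over paths and (2.4) prove the claim.

Fix a regular $Y$ with $n+1$ points, of which $n_0$ are inner, and let $V(Y)$ be its energy. By the GNZ formula, the Palm density of the event that the neighbourhood equals $Y$ is
$$
\rho_*^{-1}z^{n+1}e^{-V(Y)}\,\mathbb E\,\Pi_1,\qquad\text{with}\quad 1-\psi(w)=\prod_{y\text{ inner}}\mathbf 1_{|w-y|>R'}\prod_{y\text{ not inner}}e^{-v(w-y)} .
$$
Here $\int\psi\le n_0|B(0,R')|+(n+1-n_0)\int f$. By (3.3) and the definition of $z$, this density is at least
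$$
(1-C\epsilon^{1/3})\,\rho^ne^{-V(Y)}\exp\Big(-n_0\,\rho\int_{B(0,R')}e^{-v}\Big).
$$
Without the prefactor, this is exactly the density of $Y$ in the tree system. The total variation bound follows. Since $\lambda\le z$, the mean size is at most $\sum_{j\le k}(z|B(0,R')|)^j\le e^{Cdk}$.

⋄ *Step 4: The model (MK).* The vectors $x_{ij}$, $i<j$, are independent with density proportional to $e^{-v}$. Explore the neighbourhood breadth first, stopping at $e^d$ vertices. Replacing the binomial offspring laws by the Poisson ones, and excluding edges to vertices already found, costs at most $e^{Cd}/N$ in total variation. Since $N\ge d^d$, we conclude by (2.4). The bound on the mean size follows by counting paths. ∎

**Remark 3.3.** Suppose that packings of density $e^{\theta d}2^{-d}$ exist for some $\theta>0$ and infinitely many $d$. Dilate one by $e^{\theta/2}=1+2s$, and put at most one particle within distance $s$ of each centre. These particles do not interact, so as $L\to\infty$,
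$$
\omega_dP\ge e^{\theta d/2}\log(1+z\omega_ds^d).
$$
This contradicts (3.1) when $b>\log(1/s)$. Thus (3.1) for all $\varphi$ would imply that the optimal packing density is $2^{-d+o(d)}$.

## 4. A hierarchy indexed by depth

### 4.1. A priori estimates

**Lemma 4.1.** *If $y'=y+\delta/d$, then, with $C$ depending only on $\bar v$,*
$$
|F(h(y'))-F(h(y))|\le C\big(q_y(\delta)+q_{y'}(\delta)\big), \tag{4.1}
$$
$$
|w\cdot(G(y')-G(y))|\le C\big(q_y(w)q_y(\delta)+q_{y'}(w)q_{y'}(\delta)\big). \tag{4.2}
$$

*Proof.* If neither vector is a contact, both left sides vanish. If $|\delta|^2\ge d$, then $q(\delta)\ge1$ at any contact, and we use that $F$ is bounded. Otherwise assume by symmetry that $|y|\le1$. Then (2.1) gives $|h(y')-h(y)|\le2q_y(\delta)$, and we conclude from
$$
G(y')-G(y)=\big(F(h(y'))-F(h(y))\big)y+F(h(y'))\,\delta/d. \qquad ∎
$$

For any vertex of a tree system, and for any particle of (MK), we have at each time
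$$
\mathbb E\,e^{d\|Q_i^+\|/16}\le e^{C_0(1+\varphi)d}, \tag{4.3}
$$
with $C_0$ universal. To see this, fix a unit vector $w$. The vectors entering $Q_i^+$ are isotropic and their mean number is $O(\varphi d)$. The exponential formula for Poisson or binomial processes gives $\mathbb E\,e^{d\,w\cdot Q_i^+w/8}\le e^{C(1+\varphi)d}$, since the parent edge adds at most $2$ to $\|Q_i^+\|$. Now use a $\frac14$-net of the sphere with $9^d$ points.

**Definition 4.2.** Let $\mathcal N$ be the $(R,\ell)$-neighbourhood at time $0$. A trajectory is *good at depth $\ell$* if, throughout $[0,T]$:

* the edges of $\mathcal N$ have length at most $R'$;
* every contact of an inner vertex is an edge of $\mathcal N$;
* $\|Q_i\|\le\Lambda$ at every inner vertex.

Here $\Lambda\ge2$ is a constant chosen so that (4.3) gives $\mathbb P(\|Q_i^+\|>\Lambda/2)\le e^{-3d}$.

**Lemma 4.3.** *A tree system of depth $\ell$ is good at depth $\ell$ with probability at least $1-e^{-d}$. The particle systems of Theorem 1.1 are good at depth $k$ with probability $1-o(1)$.*

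*Proof.* Let $\mathcal N'(t)$ be the $(R',\ell)$-neighbourhood at time $t$, and let $S(t)=\max_{i\in\mathcal N'(t)}|p_i(t)|$. This process is stationary. Given the positions, the momenta are standard Gaussian, so
$$
\mathbb E\big[e^{S^2/4}\,\big|\,\text{positions}\big]\le2^{d/2}|\mathcal N'|.
$$
Let $\Omega$ be the event $\int_0^TS^2\,dt\le d^{1.1}$. On the tree, (2.4) and Jensen's inequality give $\mathbb P(\Omega^c)\le e^{-2d}$.

For the particle systems, Proposition 3.1 gives $\mathbb P(|\mathcal N'|>e^d)\le Ce^{-\kappa d}$ and $\|\log|\mathcal N'|\|_{L^2}\le Cdk$. Hence
$$
\mathbb ES^2\le2d+4\,\mathbb E\log|\mathcal N'|\le Cd,
$$
and $\mathbb P(\Omega^c)\to0$.

Work on $\Omega$. As long as the edges of $\mathcal N$ have length at most $R'$, each vertex of $\mathcal N$ lies in $\mathcal N'(t)$ with no greater depth. Thus, if $i$ is inner and $|x_{ij}(t)|\le R'$, both $i$ and $j$ lie in $\mathcal N'(t)$, and $|\dot x_{ij}|\le2S/d$. Moreover
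$$
\frac2d\int_0^TS\,dt\le2\sqrt T\,d^{-0.45}<d^{-0.4}.
$$
By continuity, no edge of $\mathcal N$ reaches length $R'$. Likewise, no particle initially farther than $R$ from an inner vertex comes into contact with it.

Finally, take the grid $t_n=nd^{-2}$. In one time step, the vectors just considered move by at most $2d^{-1.45}<1/d$. Hence $Q_i(t)\le2Q_i^+(t_n)$ for $t\in[t_n,t_{n+1}]$ and $i$ inner.

On the tree, (2.4) and (4.3) show that $\|Q_i^+(t_n)\|\le\Lambda/2$ for all $n$ and all inner vertices of $\mathcal N'(t_n)$, except with probability $e^{-2d}$. For the particle systems, stationarity and Proposition 3.1 add at most $Cd^2e^{-\kappa d}$. ∎

### 4.2. Stability on the hierarchy

**Proposition 4.4.** *The particle system can be coupled with a tree system of depth $k$, or of depth $k+1$, so that the following holds with probability $1-o(1)$. On $[0,T]$, the root momenta differ by at most $C/d$, and so do the gaps of all root edges of initial length at most $R$.*

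*Proof.* By Proposition 3.1 and Lemma 4.3, we may assume that the $(R,k)$-neighbourhoods coincide, that they carry the same initial momenta and noises, and that both trajectories are good at depth $k$.

Let $\delta_i$ be the difference of the displacements $u_i$. Then $\ddot\delta_i+\zeta\dot\delta_i=\mathcal F_i-\mathcal F_i'$, with zero initial data. An inner vertex has at most $\Lambda d$ contacts in each system. By (4.2) and the Cauchy–Schwarz inequality,
$$
|\mathcal F_i-\mathcal F'_i|\le C\sqrt d\,\max\{|\delta_j|:\ j=i\text{ or }j\text{ adjacent to }i\text{ in }\mathcal N\}. \tag{4.4}
$$
We also have the crude bound $|\mathcal F_i|+|\mathcal F_i'|\le Cd$.

Let $e_n(t)$ be the maximum of $|\delta_i(t)|$ over vertices of depth at most $n$. Then
$$
e_n(t)\le C\sqrt d\int_0^t(t-s)\,e_{n+1}(s)\,ds\quad(n\le k-2),\qquad e_{k-1}\le Cd .
$$
Iterating, and using $k^2\ge d^{0.6}$, we get
$$
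e_2\le Cd\,\frac{(C\sqrt d)^{k-3}}{(2k-6)!}\le d^{-2}.
$$
The conclusion follows from (4.4) and (2.1). ∎

## 5. Adding a branch

This section concerns tree systems only.

### 5.1. The linearized dynamics

Let $\mathcal K(t,s)w$ be the value $(\xi,\dot\xi)(t)$ of the solution of
$$
\ddot\xi+\zeta\dot\xi=D\mathcal F\,\xi
$$
started at time $s$ from $\xi=0$, with $\dot\xi=w$ at the root and $\dot\xi=0$ elsewhere. The derivative $D\mathcal F$ is taken in $u$, and vectors indexed by vertices carry the $\ell^2$ norm.

Let $K(t,s)$ be the root component of $\dot\xi$, that is, $K(t,s)=\partial p_0(t)/\partial p_0(s)$. Set $\mathcal J=\sup_{s\le t\le T}\|\mathcal K(t,s)\|$.

**Lemma 5.1.** *We have $\mathcal J\le C$ on good trajectories, and $\|\mathcal J\|_{L^q}\le C$ for each $q<\infty$.*

*Proof.* Summing (2.2) over edges gives
$$
\sum_{ij}q_{x_{ij}}(w_i-w_j)^2\le2\max_i\|Q_i\|\,|w|^2. \tag{5.1}
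$$
With (4.2), this gives $\|D\mathcal F\|\le C\max_i\|Q_i\|$. On a good trajectory, $\mathcal N$ does not interact with the rest of the tree, and its non-inner vertices have a single edge. Hence $\mathcal J\le C$.

In general, $\mathcal J\le\exp(C+C\int_0^T\max_i\|Q_i\|)$, with the maximum over the whole tree. By (2.4), (4.3) and Jensen's inequality, $\|\mathcal J\|_{L^{2q}}\le e^{Ck\log d}$. The bad event has probability at most $e^{-d}$, so Hölder's inequality concludes. ∎

### 5.2. Response to a new branch

Let $\mathsf A,\mathsf B$ be independent tree systems of depths $\ell$ and $\ell-1$, with roots $0$ and $1$. Let $p^{\mathsf A},p^{\mathsf B}$ be their root momenta when they evolve separately, and define $u^{\mathsf A},K^{\mathsf A},u^{\mathsf B},K^{\mathsf B}$ likewise.

The *joined system* has the same initial data and noises, and one more edge, with $x_{01}(0)=x$. We write $p_0,p_1$ for its momenta and $h_t=h(x_{01}(t))$.

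For $a\le h(R)$, let $\mathbb P_a$ be the law under which $h(x)=a$ and $n=x/|x|$ is uniform and independent of $\mathsf A,\mathsf B$. By Mecke's formula, the expectation of a sum over the root's neighbours in $\mathcal N$ equals
$$
d\int\mathbb E_a[\,\cdot\,]\,\mu_d(da),\qquad \mu_d(da)=\varphi\Big(1+\frac{2a}d\Big)_+^{d/2-1}e^{-\bar v(a)}da. \tag{5.2}
$$
The measures $\mu_d$ converge to $\mu$ in total variation on each $(-\infty,a_*]$.

Let $\mathcal G$ be the event that $\mathsf A$, $\mathsf B$ and the joined system are all good. The root has a Poisson number of neighbours in $\mathcal N$, with mean $e^{o(d)}$. Lemma 4.3, (5.2) and the Cauchy–Schwarz inequality therefore give
$$
\int_{a\le h(R)}\mathbb P_a(\mathcal G^c)\,\mu_d(da)\le e^{-d/3}. \tag{5.3}
$$

**Lemma 5.2.** *On $\mathcal G$ we have $|p_0-p^{\mathsf A}|+|p_1-p^{\mathsf B}|\le C$. Moreover, for $q<\infty$ and uniformly in $a\le h(R)$,*
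$$
\Big\|\mathbf 1_{\mathcal G}\sup_{t\le T}\Big|p_0(t)-p^{\mathsf A}(t)-\int_0^tK^{\mathsf A}(t,s)x\,F(h_s)\,ds\Big|\Big\|_{L^q(\mathbb P_a)}\le Cd^{-0.05}.
$$
*The same holds with $(p_0,\mathsf A,x)$ replaced by $(p_1,\mathsf B,-x)$.*

*Proof.* Work on $\mathcal G$ and restrict to the vertices of $\mathcal N$. Let $u$ and $u+\delta$ be the separate and joined displacements. Let $\mathcal F$ be the force field without the new edge. Write $\iota w$ for the vector equal to $w$ at $0$, to $-w$ at $1$, and to zero elsewhere. Then
$$
\ddot\delta+\zeta\dot\delta=\mathcal F(u+\delta)-\mathcal F(u)+F(h_t)\,\iota x_{01}(t).
$$
The last term is bounded. By (4.2) and (5.1), $|\mathcal F(u+\delta)-\mathcal F(u)|\le C|\delta|$. Hence $|\delta|+|\dot\delta|\le C$.

Let $\xi$ solve $\ddot\xi+\zeta\dot\xi=D\mathcal F(u)\xi+F(h_t)\,\iota x$ with zero data, and put $\eta=\delta-\xi$. We estimate the remainder
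$$
\mathcal E=\mathcal F(u+\delta)-\mathcal F(u)-D\mathcal F(u)\delta .
$$
For an edge $e=ij$, let $y_e$ be its current vector in the separate motion. Put $w_e=w_i-w_j$ and $\tilde q_e(w)^2=(y_e\cdot w_e)^2+|w_e|^2/d$.

Only the set $\mathsf E$ of edges that are contacts in at least one of the two motions contributes to $\mathcal E$. The two vectors of such an edge differ by at most $C/d$, so (5.1) gives
$$
\sum_{e\in\mathsf E}\tilde q_e(w)^2\le C|w|^2 .
$$
By (2.1) and Taylor's formula, edge $e$ contributes at most $C\tilde q_e(\delta)^2\tilde q_e(w)$ to $|w\cdot\mathcal E|$. Therefore
$$
|\mathcal E|\le C\max_{e\in\mathsf E}\tilde q_e(\delta)\le C\Big(\max_{e\in\mathsf E}|y_e\cdot\xi_e|+|\eta|+d^{-1/2}\Big).
$$

By Duhamel's formula and the boundedness of $F$,
$$
\max_{e\in\mathsf E}|y_e\cdot\xi_e(t)|\le C\int_0^t\max_{e\in\mathcal N}|n\cdot\theta_e(t,s)|\,ds .
$$
The vectors $\theta_e(t,s)$ depend only on the separate motions, so they are independent of $n$. By Lemma 5.1, they have norm at most $C$ when $\mathsf A$ and $\mathsf B$ are good.

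The variable $\sqrt d\,n\cdot\theta_e$ is thus conditionally sub-Gaussian. By (2.4), the maximum over $e$ has $L^q$ norm at most $C(d^{0.9}/d)^{1/2}=Cd^{-0.05}$ on that event.

Finally, $|x_{01}(t)-x|\le(|u^{\mathsf A}|+|u^{\mathsf B}|+C)/d$, which is $O(d^{-1/2})$ in $L^q$. Gronwall's lemma applied to $\eta$ concludes. ∎

### 5.3. Concentration of the observables

Set $\Gamma(t,s)=p_0(t)\cdot p_0(s)/d$. Each $p_0(t)$ is standard Gaussian, so $\Gamma$ is bounded in every $L^q$.

**Lemma 5.3.** *In a tree system of depth $k$ or $k+1$, let $n$ be an independent uniform unit vector. For $s\le t\le T$,*
$$
\Gamma(t,s)-\mathbb E\Gamma(t,s)\to0,\qquad n\cdot K(t,s)n-\mathbb E\Gamma(t,s)\to0\qquad\text{in }L^2 .
$$

*Proof.* For the first limit, it suffices to show that $\operatorname{Var}\chi(\Gamma)\to0$ for every bounded smooth Lipschitz $\chi$. The randomness consists of the Gaussian data $(p_0(0),W_0)$ and the independent Poisson process of branches at the root. We bound the two conditional variances.

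The derivatives of $p_0(t)$ with respect to the Gaussian data are $K(t,0)$ and $\sqrt{2\zeta}K(t,\cdot)$. By the Gaussian Poincaré inequality and Lemma 5.1, these data contribute at most $C/d$.

Let $D$ be the change of $\chi(\Gamma)$ when a branch is added. Averaging over $n$ shows that $p^{\mathsf A}\cdot K^{\mathsf A}x$ is bounded in every $L^q$. Since $p^{\mathsf A}$ is $O(\sqrt d)$ in every $L^q$, Lemma 5.2 gives
$$
\|\mathbf 1_{\mathcal G}D\|_{L^4(\mathbb P_a)}\le Cd^{-0.55}.
$$

Moreover, $D=0$ unless the separate motions bring some lift of $x$ to $\mathbb R^d$ into the unit ball. Write this lift as $(1+\tau/d)n$. Reaching the ball requires
$$
\int_0^T|n\cdot(p^{\mathsf A}-p^{\mathsf B})|\,dt\ge\tau .
$$
At each time $n\cdot(p^{\mathsf A}-p^{\mathsf B})$ has law $N(0,2)$. By Jensen's inequality, this event has probability at most $\sqrt2\,e^{-\tau_+^2/8T^2}$.

The radial intensity is at most $\varphi d\,(1+\tau/d)^{d-1}d\tau$. We separate the lifts with $\tau>d^{0.6}$, and use (5.3) and the Cauchy–Schwarz inequality for the others. The Poisson Poincaré inequality then bounds the second contribution by
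$$
Cd\int_{d^{0.6}}^\infty e^{\tau-\tau^2/8T^2}d\tau+Cd\,e^{-d/3}+Cd\cdot d^{-1.1}\Big(1+\int_0^\infty e^{\tau-\tau^2/16T^2}d\tau\Big).
$$
This tends to zero.

For the second limit, stationarity allows us to take $s=0$. Apply (2.3) to $Y=p_0(t)$ as a function of $p_0(0)$. Since $\|K\|_{\rm HS}^2\le d\mathcal J^2$,
$$
\mathbb E\Big(\Gamma(t,0)-\frac1d\operatorname{tr}K(t,0)\Big)^2\le\frac Cd .
$$
Given $K$, the variable $n\cdot Kn$ has mean $\frac1d\operatorname{tr}K$ and variance at most $C\mathcal J^2/d$. ∎

## 6. Proof of the main results: Theorems 1.1 and 1.2

*Proof of Theorem 1.1.*

⋄ *Step 1: Compactness.* In the tree system of depth $k+1$, let $c_d(t)=\mathbb E\Gamma(|t|,0)$. This function is positive definite and $c_d(0)=1$. By (1.1) and time reversal, for $t\ge0$,
$$
\dot c_d(t)+\zeta c_d(t)=\frac1d\,\mathbb E[\mathcal F_0(t)\cdot p_0(0)]=-\frac1d\,\mathbb E[\mathcal F_0(0)\cdot p_0(t)]. \tag{6.1}
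$$
The force $\mathcal F_0(0)$ is a centered Poisson sum, so $\mathbb E|\mathcal F_0|^2\le Cd$. Hence the $c_d$ are uniformly Lipschitz. Along a subsequence they converge locally uniformly to a positive definite function $c$.

By Lemma 5.3 and Proposition 4.4, $\Gamma(t,s)\to c(t-s)$ in $L^2$ for the particle system and for the tree systems of both depths. Integrating in time gives $|u_0(t)|^2/d\to\Delta(t)$ in $L^2$, uniformly on $[0,T]$.

⋄ *Step 2: The gap equation.* Take $\ell=k+1$ in Section 5.2, and let $\mathbb Q=\int_{a\le a_*}\mathbb P_a\,\mu_d(da)$. Under $\mathbb Q$ we have $|x|\to1$ in measure, and $\mathbb Q(\mathcal G^c)\le e^{-d/3}$. Lemmas 5.2 and 5.3 give, on $\mathcal G$,
$$
x\cdot p_0(t)=x\cdot p^{\mathsf A}(t)+\int_0^tc(t-s)F(h_s)\,ds+o(1). \tag{6.2}
$$
The error tends to zero in $L^2(\mathbb Q)$, boundedly in $t$. The same identity holds with $(x,p_0,p^{\mathsf A})$ replaced by $(-x,p_1,p^{\mathsf B})$.

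By independence, $p^{\mathsf A}(t)\cdot p^{\mathsf B}(s)/d$ has second moment $1/d$. With Step 1 and Lemma 5.2, this gives $|u_0-u_1|^2/2d\to\Delta$. Inserting these facts in (2.1), we find, uniformly on $[0,T]$ in $\mathbb Q$-measure,
$$
h_t=a+\int_0^tx\cdot(p^{\mathsf A}-p^{\mathsf B})\,ds+\Delta(t)+2\int_0^t\!\!\int_0^sc(s-s')F(h_{s'})\,ds'\,ds+o(1).
$$

The first integral is tight in $C([0,T])$, since its derivative is bounded in mean square. Its finite-dimensional marginals are projections, on an independent uniform direction, of vectors whose Gram matrix divided by $d$ has a deterministic limit. It therefore converges in law to $\sqrt2\int_0^t\gamma$, independently of $a$.

The solution of this Volterra equation depends continuously on its data, and $\dot\Delta=2\int_0^tc$. Hence the law of $h$ under $\mathbb Q$ converges to that of $H^a$ with $a\sim\mu|_{(-\infty,a_*]}$.

⋄ *Step 3: Self-consistency.* Take $a_*=0$. By (5.2), the right side of (6.1) is
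$$
-\int F(a)\,x\cdot p_0(t)\,d\mathbb Q .
$$
Formula (5.2) also gives $\int(|p_0(t)|^2+|p^{\mathsf A}(t)|^2)\,d\mathbb Q\le Cd$. The event $\mathcal G^c$ thus contributes $o(1)$. The term $x\cdot p^{\mathsf A}(t)$ in (6.2) has mean zero under each $\mathbb P_a$.

By Step 2, the right side of (6.1) converges to $-\int_0^tc(t-s)M(s)\,ds$. Passing to the limit in the integrated form of (6.1) proves (1.4).

⋄ *Step 4: Conclusion.* We have constructed a solution of (1.3)–(1.4), for every $\varphi$ by using (MK). It is unique by Appendix A, so the whole sequence converges. This proves (i).

The number of root edges with gap at most $a_*$ is Poisson. Divided by $d$, it converges in $L^1$ to $\mu((-\infty,a_*])>0$. So (5.2) and Step 2 give (ii) for the tree, and Proposition 4.4 transfers it to the particle system. ∎

*Proof of Theorem 1.2.* We use (MK), for which Theorem 1.1 holds at every $\varphi$. In this proof $C$ depends only on $\bar v$. By part (ii) and stationarity,
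$$
M(0)-M(t)=\lim_{d\to\infty}\frac1{2d}\,\mathbb E\sum_j\big(F(h(x_{0j}(t)))-F(h(x_{0j}(0)))\big)^2 .
$$
Apply (4.1) with $\delta=u_0(t)-u_j(t)$, and exchange $0$ and $j$ in the terms containing $u_j$. The expectation of the sum is then at most
$$
C\,\mathbb E\big[(\|Q_0(0)\|+\|Q_0(t)\|)\,|u_0(t)|^2\big].
$$
By (4.3) and part (i),
$$
M(0)-M(t)\le\Theta\,\Delta(t),\qquad\Theta=C(1+\varphi). \tag{6.3}
$$

Denote Laplace transforms by a tilde, and put $D(s)=s\tilde\Delta(s)\ge0$ for $s>0$. Equations (1.4) and (6.3) give
$$
2=D(s)\big(s^2+\zeta s+s\tilde M(s)\big)\ge D(s)\big(M(0)-\Theta D(s)\big).
$$
Since $M(0)=\varphi\int F^2e^{a-\bar v}\,da$, we have $M(0)^2>8\Theta$ for large $\varphi$. The last display then forbids the value $D=M(0)/2\Theta$.

The function $D$ is continuous and tends to $0$ at infinity. Hence $D<M(0)/2\Theta$ everywhere, and the display yields $D\le4/M(0)$.

Write $c(t)=\int\cos(\omega t)\,\nu(d\omega)$ by Bochner's theorem. Then $D(s)=2\int(s^2+\omega^2)^{-1}\nu(d\omega)$. Letting $s\to0$ gives $\int\omega^{-2}\nu(d\omega)\le2/M(0)$. Therefore
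$$
\Delta(t)=2\int\frac{1-\cos\omega t}{\omega^2}\,\nu(d\omega)\le\frac8{M(0)}. \qquad ∎
$$

## Appendix A. Uniqueness for the limiting system

Let $(c,M)$ and $(c',M')$ be two solutions of (1.3)–(1.4), and fix $t\le T$. Write $F(H_t^a)=\mathcal H(c,\gamma)$.

Since $|c|\le1$ and $F,F',F''$ are bounded, Gronwall's lemma gives two bounds, uniformly in $a$ and $\gamma$. First, $\mathcal H$ is Lipschitz in $c$ for the uniform norm on $[0,t]$. Second, $\mathcal H$ is twice differentiable in $\gamma\in L^2(0,t)$, and its second derivative has a bounded kernel.

Take independent Gaussian processes $\gamma,\gamma'$ with covariances $c,c'$, and let $\gamma_\theta=\sqrt{1-\theta}\,\gamma+\sqrt\theta\,\gamma'$. Gaussian integration by parts gives
$$
\frac d{d\theta}\,\mathbb E\,\mathcal H(c,\gamma_\theta)=\frac12\int_0^t\!\!\int_0^t(c'-c)(s-s')\;\mathbb E\,D^2\mathcal H(c,\gamma_\theta)(s,s')\,ds\,ds' .
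$$
Since $\int|F|\,d\mu<\infty$, we deduce that $|M(t)-M'(t)|\le C\sup_{[0,t]}|c-c'|$. The kernels $M,M'$ are bounded, so (1.4) implies
$$
\sup_{[0,t]}|c-c'|\le C\int_0^t\sup_{[0,s]}|c-c'|\,ds .
$$
Hence $c=c'$. ∎
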